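\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\lone}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
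\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\erfc}{erfc}

\title{Edge universality for non-normal invariant ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a complex $N\times N$ matrix with density proportional to $\exp(-N\re\Tr P(H,H^*))$, where $P$ is any non-commutative polynomial whose trace is uniformly convex. More generally, $H$ may be one of the matrices of a convex several-matrix model. We prove that the spectrum of $H$ fills a Jordan domain with only sharp edges, and that the local eigenvalue statistics at every edge point are those of the complex Ginibre ensemble. We also exclude outliers on the optimal scale and show that the outermost eigenvalue has Gumbel fluctuations. The interaction is not assumed to be small.
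\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
The non-Hermitian counterpart of a unitary invariant ensemble is a random matrix $H$ with density
\begin{equation}\label{eq:intro}
Z_N^{-1}\exp\big(-N\re\Tr P(H,H^*)\big)
\end{equation}
on the whole space $\C^{N\times N}$, where $P$ is a polynomial in two non-commuting variables. The choice $P=H^*H$ gives the Ginibre ensemble. For general $P$ the entries of $H$ are dependent. Since $H$ is not normal, the exponent is not a function of the eigenvalues, and no workable formula for their joint density is known.

We determine the behavior of the spectral edge whenever the potential in \eqref{eq:intro} is uniformly convex. The same proof applies when $H$ is coupled to further matrices. Our main result, Theorem~\ref{thm:univ}, states that at \emph{every} edge point the rescaled correlation functions converge to those of the Ginibre edge, locally in $L^1$ and at a polynomial rate. No regularity of the edge has to be assumed. Theorem~\ref{thm:shape} shows that the spectrum fills a Jordan domain with $C^{1,\alpha}$ boundary, across which the eigenvalue density has a jump of order one.

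We also describe the eigenvalues outside this domain. Theorem~\ref{thm:noout} confines them to a layer of width $O(\sqrt{\log N/N})$ and gives a local law with a logarithmic error. Theorem~\ref{thm:gumbel} shows that the number of extreme eigenvalues along any boundary arc is asymptotically Poisson. In particular, the spectral radius has Gumbel fluctuations if the potential is invariant under $H\mapsto e^{\ii\theta}H$.

\subsection{History and related results}
Non-Hermitian edge universality has been developed for two families of models. The first consists of matrices with independent entries. Tao and Vu \cite{TV} treated them under four matching moments, and Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES} removed that condition. Campbell, Cipolloni, Erd\H{o}s and Ji \cite{CCEJ}, whose paper is our starting point, proved universality at sharp edges, a local law and the absence of outliers for deformations $A+X$ of such matrices. Critical edges were studied in \cite{LZ,CEJ}, the spectral radius in \cite{CEX}, and the bulk in \cite{MO}.

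The second family consists of random \emph{normal} matrices, whose eigenvalues form a determinantal Coulomb gas. Hedenmalm and Wennman \cite{HW} proved edge universality for analytic potentials with a regular, simply connected droplet. Cronvall and Wennman \cite{CW} found a direct proof that also covers several components and hard edges. For radial potentials the Gumbel law is due to Rider \cite{Ri} and to Chafa\"i and P\'ech\'e \cite{CP}.

The ensembles \eqref{eq:intro} belong to neither family. They reduce to a Coulomb gas in special cases, for instance when $P-H^*H$ is a polynomial in $H$ alone \cite{WZ}. When $P$ depends only on $H^*H$, they are covered by the single ring theorem \cite{FZ,GKZ} and its local version \cite{BES}. For general $P$, writing $H=X_1+\ii X_2$ turns \eqref{eq:intro} into a Hermitian two-matrix model with an arbitrary polynomial interaction. The established theory of such models concerns convex or weak interactions \cite{GM,GS}. It controls traces of polynomials, which do not determine the eigenvalues of a non-normal matrix. Figalli and Guionnet \cite{FG} proved local universality for the \emph{Hermitian} matrices of weakly interacting several-matrix models. Macroscopic spectral boundaries of invariant non-Hermitian ensembles are studied in the physics literature, see e.g.\ \cite{BP}. To our knowledge, edge universality for general $P$ was open even for small perturbations of the Ginibre potential.

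Our results concern the complex symmetry class, and convexity is essential to the proofs. We do not treat deterministic deformations.

\subsection{About the proofs}
The comparison arguments of \cite{CES,CCEJ} rest on the Hermitization and on independence of the entries. We use neither. The proof has three steps.

\emph{An effective potential.} In the Schur form of $H$, the first eigenvalue $z$ interacts with the remaining block $Y$ through the Coulomb repulsion and through the rest of the first row. Integrating out this row produces a potential $G(z,Y)$. We show that $G$ is convex and smooth in $z$, and that a bounded perturbation of $Y$ of rank $n$ changes it by only $O(n/N)$. Therefore all eigenvalues feel the same deterministic convex potential $Q$, up to an error $O(\log N/N)$.

\emph{The characteristic polynomial.} The equilibrium measure of a uniformly convex potential has no singular boundary points. We prove this with the gradient map, following the ideas of Lewy and Stampacchia \cite{LS} and Kinderlehrer \cite{Ki} on concave obstacles. We then adapt Ameur's Lagrange polynomial argument for Coulomb gases \cite{Am} and add a minimum principle. This determines $\log|\det(H-z)|$ up to an additive constant and an error $O(\log N)$.

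\emph{Local analysis.} An error $O(\log N)$ per particle is too large for a global comparison with a Coulomb gas. Instead we condition on the eigenvalues outside a small disc, as was done for Hermitian matrices in \cite{ERSY,BEY}. The eigenvalues inside are then almost determinantal, with a rough random weight. We show that the estimate from the second step already identifies their kernel. The use of the extremal property of reproducing kernels goes back to Lubinsky \cite{Lu}, and the scheme of a Paley--Wiener upper bound and a peak function lower bound is that of \cite{CW}. Here both bounds come from contour integrals over the boundary of the disc. They gain more than any power of $N$, so the weight is needed only up to polynomial factors.

\subsection{Notation}
We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. Bold letters denote $m$-tuples of matrices, with $\|\bH\|=\max_i\|H_i\|$, $\|\bH\|_2^2=\sum_i\|H_i\|_2^2$ and $\|\bH\|_1=\sum_i\|H_i\|_1$. A function of a tuple is \emph{invariant} if simultaneous unitary conjugation does not change it. We write $B(z,s)$ for an open disc, $x_\pm=\max(\pm x,0)$, and $\Delta=4\partial\bar\partial$.

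Throughout, $N$ is large and $D>0$ is arbitrary but fixed. An event holds \emph{with high probability} if its probability is at least $1-CN^{-D}$. Constants $c,C>0$ may depend on $P$ and on fixed parameters such as $D$, but never on $N$ or on the base point. The symbol $O(N^{-\infty})$ denotes a quantity smaller than every power of $N$.

\section{Model and Main Results}

Fix $m\ge1$ and a polynomial $P$ in $2m$ non-commuting variables, without constant or linear terms. Let $\mathfrak d$ be an upper bound for $m$, for the degree of $P$, and for the moduli of its coefficients. For a tuple $\bH$ of complex square matrices of any size, set
\[
V(\bH):=\re\Tr P(H_1,H_1^*,\dots,H_m,H_m^*)\quad\text{if }\|\bH\|\le R,\qquad V(\bH):=+\infty\quad\text{otherwise}.
\]
The main case is $R=\infty$. A finite cutoff lets us include potentials that are convex only on a large ball.

\begin{assump}\label{ass}
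The function $V(\bH)-\|\bH\|_2^2$ is convex for every matrix size, and $R_0\le R\le\infty$, where $R_0=R_0(\mathfrak d)$ is given in \eqref{eq:const}.
\end{assump}

When $R=\infty$, every uniformly convex polynomial potential takes this form after a scalar shift and a rescaling.

\begin{defn}
The tuple $\bH$ of $N\times N$ matrices has Lebesgue density proportional to $e^{-NV(\bH)}$. We put $H:=H_1$ and denote its eigenvalues by $\lambda_1,\dots,\lambda_N$.
\end{defn}

Assumption~\ref{ass} is in force in the rest of the paper.

\subsection{The effective potential}
For $\lambda\in\C^n$ and a tuple $\bY$ of size $N-n$, let
\[
\lambda\oplus\bY:=(\mathrm{diag}(\lambda)\oplus Y_1,\ 0_n\oplus Y_2,\ \dots,\ 0_n\oplus Y_m).
\]
Let $\caE_n$ be the linear space of tuples $\bX$ of size $N$ such that all entries $(i,j)$ with $i,j>n$ vanish and $X_1$ is strictly upper triangular. We fix constants
\begin{equation}\label{eq:const}
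\begin{gathered}
r:=8+\sqrt m,\qquad \bbD:=\{z\in\C:|z|\le4r\},\\
K\ge4r+\sqrt{2m}+\max_{z\in\bbD}|P(z,\bar z,0,\dots,0)|^{1/2},\qquad R_0:=6K,
\end{gathered}
\end{equation}
with $K$ depending only on $\mathfrak d$.

\begin{defn}[Effective potential]
For $z\in\bbD$ and a tuple $\bY$ of size $N-1$ with $\|\bY\|\le2K$, let
\begin{equation}\label{eq:G}
G(z,\bY):=-\frac1N\log\int_{\bb\in\caE_1,\ \|\bb\|_2\le K}e^{-N[V(z\oplus\bY+\bb)-V(\bY)]}\,\dd\bb .
\end{equation}
Let $\bH^\circ$ be obtained from $\bH$ by deleting the first row and column. The effective potential is
\[
Q(z):=\E\big[G(z,\bH^\circ)\,\big|\,\|\bH\|\le r\big],\qquad z\in\bbD .
\]
\end{defn}

For $m=1$, the function $G$ is the free energy of the row vector $b^*$ in the matrix $\left(\begin{smallmatrix}z&b^*\\0&Y\end{smallmatrix}\right)$. For the Ginibre ensemble, $Q(z)=|z|^2$ up to a constant.

Let $\mu$ be the equilibrium measure of $Q$, that is, the probability measure on $\bbD$ that minimizes $\int Q\,\dd\mu-\iint\log|z-w|\,\dd\mu(z)\dd\mu(w)$. We write
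\[
\bbS:=\supp\mu,\qquad\sigma:=\tfrac14\Delta Q .
\]
Like the Brown measure in \cite{CCEJ}, these deterministic objects depend on $N$.

\begin{thm}[All edges are sharp]\label{thm:shape}
There is $\alpha\in(0,1)$ such that $\bbS$ is the closure of a Jordan domain whose boundary is of class $C^{1,\alpha}$, uniformly in $N$. Moreover, $\dd\mu=\pi^{-1}\sigma\lone_\bbS\,\dd^2z$, where $1\le\sigma\le C$ and $|\nabla\sigma|\le C$.
\end{thm}

\subsection{Universality at the edge}
For $z_0\in\partial\bbS$, let $\nu\in\C$ be the outer unit normal at $z_0$. The local coordinate at $z_0$ is
\begin{equation}\label{eq:xi}
\xi=x+\ii y:=\sqrt{N\sigma(z_0)}\;\bar\nu\,(z-z_0).
\end{equation}
Let $\xi_1,\dots,\xi_N$ be the eigenvalues of $H$ in this coordinate. Their correlation functions are defined by $\E\sum F(\xi_{j_1},\dots,\xi_{j_k})=\int Fp_k^{(N)}$, where the sum runs over distinct indices. The correlation functions at the edge of the complex Ginibre ensemble \cite{FH} are
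\[
p_k^{\rm Gin}(w_1,\dots,w_k)=\det\left[\frac1{2\pi}\erfc\Big(\frac{w_i+\bar w_j}{\sqrt2}\Big)e^{w_i\bar w_j-|w_i|^2/2-|w_j|^2/2}\right]_{i,j\le k}.
\]

\begin{thm}[Edge universality]\label{thm:univ}
There is $c>0$ such that for every $k\ge1$ and every compact set $\mathcal C\subset\C^k$,
\[
\sup_{z_0\in\partial\bbS}\ \int_{\mathcal C}\big|p_k^{(N)}-p_k^{\rm Gin}\big|=O(N^{-c}).
\]
\end{thm}

\subsubsection{Examples}
Up to a shift and a rescaling, the following models satisfy Assumption~\ref{ass}.
\begin{itemize}
\item[(a)] $V=\Tr[H^*H+\sum_jg_j(L_j^*L_j)^{p_j}]$, where $L_j=a_jH+b_jH^*$, with arbitrary $a_j,b_j\in\C$, $g_j\ge0$ and integers $p_j\ge1$.
\item[(b)] $H=X_1+\ii X_2$, where $X_1,X_2$ are two matrices of a Hermitian several-matrix model with a uniformly convex polynomial potential. One pairs the Hermitian matrices into complex ones, after adding an independent GUE matrix if their number is odd.
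\item[(c)] $H=A+X$, where $A$ and $X$ are independent and each has a uniformly convex density \eqref{eq:intro}. One takes $\bH=(A+X,X)$.
\item[(d)] $V=2\|\bH\|_2^2+t\re\Tr P_1$ with $R=R_0$, where $P_1$ is any polynomial without constant or linear terms and $|t|$ is small. Note that $R_0$ can be fixed before $t$.
\end{itemize}

\subsection{No outliers and the outermost eigenvalues}

\begin{thm}[No outliers and local law]\label{thm:noout}
With high probability the following statements hold.
\begin{itemize}
\item[(i)] $\max_j\dist(\lambda_j,\bbS)\le C\sqrt{\log N/N}$.
\item[(ii)] For all $z_0\in\C$, $s\ge N^{-1/2}$ and $g\in C_c^2(B(0,1))$,
\[
\Big|\sum_jg\Big(\frac{\lambda_j-z_0}s\Big)-N\int g\Big(\frac{z-z_0}s\Big)\dd\mu(z)\Big|\le C\|\Delta g\|_\infty\log N .
\]
\end{itemize}
\end{thm}

The next theorem shows that the scale in (i) is optimal. For an arc $\Gamma\subset\partial\bbS$ let $\ell(\Gamma):=\int_\Gamma\sqrt\sigma\,|\dd z|$, and let $\ell:=\ell(\partial\bbS)$. For $z\notin\bbS$ choose measurably a nearest point $\hat z\in\partial\bbS$, and set
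\[
T(z):=2N\sigma(\hat z)|z-\hat z|^2-s_N,\qquad s_N:=\log\frac{\ell\sqrt N}{(2\pi)^{3/2}\log N}.
\]
On $\bbS$ we put $T:=-\infty$.

\begin{thm}[Gumbel law]\label{thm:gumbel}
Fix $s\in\R$. The number of $j$ with $T(\lambda_j)>s$ and $\hat\lambda_j\in\Gamma$ is within total variation distance $o(1)$ of a Poisson variable with mean $e^{-s}\ell(\Gamma)/\ell$, uniformly in the arc $\Gamma$. In particular,
\[
\P\big(\max_jT(\lambda_j)\le s\big)\to\exp(-e^{-s}).
\]
If $V(e^{\ii\theta}\bH)=V(\bH)$ for all real $\theta$, then $\bbS$ is a disc $\{|z|\le\rho\}$, and
\[
\sqrt{8N\sigma(\rho)s_N}\,\Big(\max_j|\lambda_j|-\rho-\sqrt{\frac{s_N}{2N\sigma(\rho)}}\Big)
\]
converges in distribution to the same Gumbel law.
\end{thm}

For the Ginibre ensemble $\rho=\sigma=1$ and $\ell=2\pi$, and we recover the normalization of \cite{Ri}.

\subsection{Organization of the proof}
Section~\ref{sec:prelim} states the properties of $G$ and of $\mu$, and derives Theorems~\ref{thm:shape} and \ref{thm:noout} from them. Section~\ref{sec:main} reduces Theorems~\ref{thm:univ} and \ref{thm:gumbel} to two propositions, which are proved in Sections~\ref{sec:det} and \ref{sec:kernel}. The properties of $G$ are proved in Section~\ref{sec:G}, and those of $\mu$ in Appendix~\ref{app}. These last two parts do not use the preceding proofs.

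\section{Preliminaries and the proofs of Theorems \ref{thm:shape} and \ref{thm:noout}}\label{sec:prelim}

\subsection{Preliminary results}
The eigenvalues of $H$ are almost surely distinct. For a set $J$ of indices, let $\bH^J$ be the compression of $\bH$ to the orthogonal complement of the eigenvectors of $H$ for $\lambda_j$, $j\in J$. It is defined up to unitary conjugation. Its first matrix has the eigenvalues $\lambda_j$, $j\notin J$. Define
\[
W(\lambda,\bY):=\int_{\caE_n}e^{-NV(\lambda\oplus\bY+\bX)}\,\dd\bX,\qquad p_\bY(z):=\det(z-Y_1).
\]

\begin{lem}\label{lem:schur}
Let $1\le n<N$. There is a constant $Z_{N,n}$ such that for every measurable $\phi\ge0$ that is invariant in its last argument,
\begin{multline}\label{eq:schur}
\E\sum_{j_1,\dots,j_n\ \mathrm{distinct}}\phi\big(\lambda_{j_1},\dots,\lambda_{j_n},\bH^{\{j_1,\dots,j_n\}}\big)\\
=\frac1{Z_{N,n}}\int\phi(\lambda,\bY)\prod_{i<j\le n}|\lambda_i-\lambda_j|^2\prod_{i\le n}|p_\bY(\lambda_i)|^2\,W(\lambda,\bY)\,\dd\lambda\,\dd\bY .
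\end{multline}
For almost every $\bY$ with $\|\bY\|\le r$, the function $W(\cdot,\bY)$ is symmetric on $\bbD^n$.
\end{lem}

\begin{proof}
The partial Schur decomposition of $H$ (see e.g.\ \cite[Section 4]{MO}) has the two products in \eqref{eq:schur} as its Jacobian. Conjugating $H_2,\dots,H_m$ by the same unitary matrix $U$ preserves Lebesgue measure and gives $\bH=U(\lambda\oplus\bY+\bX)U^*$ with $\bX\in\caE_n$. Since $V$ is invariant, $U$ integrates out, and \eqref{eq:schur} follows.

The left side of \eqref{eq:schur} does not change when the first $n$ arguments of $\phi$ are permuted, and $W$ is invariant in $\bY$. Hence $W$ is symmetric almost everywhere. For $\|\bY\|\le r$ it is positive near $\bbD^n$, and log-concave in $\lambda$ by Pr\'ekopa's theorem \cite{BL}. It is therefore continuous on $\bbD^n$.
\end{proof}

The following proposition is the main probabilistic input. It is proved in Section~\ref{sec:G}.

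\begin{prop}\label{prop:G}
The function $G$ is invariant in $\bY$ and has the following properties.
\begin{itemize}
\item[(i)] $G(z,\bY)-|z|^2$ is convex in $z$, and the $z$-derivatives of $G$ of orders $1,2,3$ are bounded by $C$. Hence the same holds for $Q$.
\item[(ii)] $|G(z,\bY)-G(z,\widetilde\bY)|\le C\|\bY-\widetilde\bY\|_1/N$.
\item[(iii)] Call a tuple $\bY$ of size $N-n$ \emph{typical} if
\[
\|\bY\|\le r\qquad\text{and}\qquad\sup_{z\in\bbD}|G(z,0_{n-1}\oplus\bY)-Q(z)|\le C_1\frac{n+\log N}N .
\]
For a suitable constant $C_1$, with high probability $\|\bH\|\le r$ and all compressions of $\bH$ to subspaces of codimension $1\le n<N$ are typical.
\item[(iv)] For $\lambda=(z,\lambda')\in\bbD\times\bbD^{n-1}$ and $\|\bY\|\le r$,
\begin{equation}\label{eq:WG}
W(\lambda,\bY)=\big(1+O(e^{-N})\big)\int_{\|\bX'\|\le K}e^{-NV(\bY')-NG(z,\bY')}\,\dd\bX',\qquad\bY':=\lambda'\oplus\bY+\bX'.
\end{equation}
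Here $\bX'$ ranges over the space $\caE_{n-1}$ for size $N-1$. For $n=1$ there is no integral and $\bY'=\bY$.
\end{itemize}
\end{prop}

Next we turn to the equilibrium measure. Let
\[
\check Q(z):=\int\log|z-w|^2\,\dd\mu(w)+\mathrm{const},\qquad u:=Q-\check Q,
\]
with the constant chosen so that $u\ge0$ on $\bbD$ and $u=0$ on $\bbS$ \cite{ST}. The following deterministic statement is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:drop}
Let $Q$ be any function on $\bbD$ such that $Q-|z|^2$ is convex, $\|\nabla Q\|_{C^{1,1}}\le C_0$, and $Q$ attains its minimum in $\{|z|\le2r\}$. Then $\bbS=\{u=0\}\subset\{|z|\le2r+3\}$ is the closure of a Jordan domain with $C^{1,\alpha}$ boundary, and $\dd\mu=\pi^{-1}\sigma\lone_\bbS\,\dd^2z$. For $z_0\in\partial\bbS$ with outer normal $\nu$, and for $|z|\le3r$,
\begin{equation}\label{eq:u}
u(z)=2\sigma(z_0)\big(\re\bar\nu(z-z_0)\big)_+^2+O(|z-z_0|^{2+\alpha}),\qquad u(z)\ge c\dist(z,\bbS)^2 .
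\end{equation}
All constants, including $\alpha\in(0,1)$ and the sizes and norms of the boundary charts, depend only on $C_0$ and $r$.
\end{prop}

\subsection{The characteristic polynomial}
Let $p(z):=\det(z-H)$.

\begin{prop}\label{prop:logdet}
The potential $Q$ attains its minimum in $\{|z|\le2r\}$. With high probability there is a random $M>0$ such that for all $z\in\C$ and all $j$,
\begin{gather}
N^{-C}\min\{1,\dist(z,\Spec H)\}^2\le M^{-1}|p(z)|^2e^{-N\check Q(z)}\le1,\label{eq:p}\\
|p'(\lambda_j)|^2\ge N^{-C}Me^{NQ(\lambda_j)}.\label{eq:p'}
\end{gather}
Moreover, for every Borel set $\Omega\subset\C$,
\begin{equation}\label{eq:wegner}
\P(\Spec H\cap\Omega\ne\emptyset)\le N^C|\Omega|+CN^{-D}.
\end{equation}
\end{prop}

\begin{proof}
Let $\psi_j(z):=|p(z)/(z-\lambda_j)|^2e^{-NQ(z)}$. On a disc of radius $N^{-1/2}$, the function $NQ$ differs from an affine function by $O(1)$. Subharmonicity therefore gives
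\begin{equation}\label{eq:submean}
\sup_{|z|\le3r}\psi_j(z)\le CN\int_\bbD\psi_j .
\end{equation}
Choose $j$ uniformly at random and condition on the unitary equivalence class of $\bY=\bH^{\{j\}}$. This fixes $\psi_j=|p_\bY|^2e^{-NQ}$. By Lemma~\ref{lem:schur}, the conditional density of $\lambda_j$ is proportional to $|p_\bY(z)|^2W(z,\bY)$. If $\bY$ is typical, then by \eqref{eq:WG} this density is at most $N^C\psi_j(z)/\int_\bbD\psi_j$ on $\bbD$. Together with \eqref{eq:submean}, Proposition~\ref{prop:G}(iii) and a union bound over $j$, this proves \eqref{eq:wegner}.

The same density bound shows that the event $\{\lambda_j\in\bbD,\ \psi_j(\lambda_j)\le N^{-C'}\int_\bbD\psi_j\}$ has conditional probability at most $|\bbD|N^{C-C'}$. We take $C'$ large and use \eqref{eq:submean}. With high probability, all $j$ then satisfy
\begin{equation}\label{eq:fekete}
|\lambda_j|\le r,\qquad\sup_{|z|\le3r}\psi_j(z)\le N^C\psi_j(\lambda_j)=N^C|p'(\lambda_j)|^2e^{-NQ(\lambda_j)} .
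\end{equation}
We work on this event.

Let $z_*$ minimize $Q$ over $\{|z|\le2r\}$, and suppose that $|z_*|=2r$. Uniform convexity gives $Q(\lambda_1)\ge Q(z_*)+r^2$. Also $|z_*-\lambda_i|\ge r\ge|\lambda_1-\lambda_i|/2$ for all $i$. Hence $\psi_1(z_*)\ge4^{-N}e^{Nr^2}\psi_1(\lambda_1)$, which contradicts \eqref{eq:fekete}. Thus $|z_*|<2r$, so $z_*$ minimizes $Q$ over $\bbD$, and Proposition~\ref{prop:drop} applies.

Put $M:=\max_\bbS|p|^2e^{-NQ}$. Since $M\le C\max_\bbS\psi_j$, the bound \eqref{eq:fekete} gives \eqref{eq:p'}. The function
\[
v:=\log|p|^2-N\check Q-\log M
\]
has a finite limit at infinity. It is subharmonic outside $\bbS$ and nonpositive on $\bbS$. Hence $v\le0$, which is the upper bound in \eqref{eq:p}.

Since $\mu$ has a bounded density, $\check Q$ is $C$-Lipschitz. Cauchy's estimate on discs of radius $1/N$ now gives
\begin{equation}\label{eq:cauchy}
|p'(z)|^2+|p''(z)|^2\le CN^4Me^{N\check Q(z)} .
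\end{equation}
By \eqref{eq:p'}, \eqref{eq:cauchy} and $Q\ge\check Q$, there is $C''$ such that $|p(z)|\ge s|p'(\lambda_j)|/2$ whenever $|z-\lambda_j|=s\le N^{-C''}$. On these circles $v\ge2\log s-C\log N$. As $v$ is superharmonic away from the eigenvalues, the same bound holds on $\{z:\dist(z,\Spec H)\ge s\}$. The choice $s=\min\{N^{-C''},\dist(z,\Spec H)\}$ gives the lower bound in \eqref{eq:p}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:shape} and \ref{thm:noout}}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
By Propositions~\ref{prop:G}(i) and \ref{prop:logdet}, the potential $Q$ satisfies the hypotheses of Proposition~\ref{prop:drop}, with $C_0$ independent of $N$. The bounds on $\sigma$ follow from Proposition~\ref{prop:G}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noout}]
Comparing \eqref{eq:p'} with \eqref{eq:cauchy} gives $Nu(\lambda_j)\le C\log N$. Part (i) follows from \eqref{eq:u}.

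For (ii), let $f(z):=g((z-z_0)/s)$. The difference to be estimated equals $(4\pi)^{-1}\int v\,\Delta f$. By \eqref{eq:p}, we have $|v|\le C\log N$ outside the discs $B(\lambda_j,N^{-2})$, and the integral of $|v|$ over these discs is $O(N^{-3}\log N)$. The claim follows because $\Delta f$ is bounded by $s^{-2}\|\Delta g\|_\infty$ and supported in a disc of radius $s$.
\end{proof}

\section{Proofs of Theorems \ref{thm:univ} and \ref{thm:gumbel}}\label{sec:main}

\subsection{Conditional correlation functions}
Fix $z_0\in\partial\bbS$. We regard functions of $z$ as functions of the coordinate $\xi=x+\ii y$ from \eqref{eq:xi}. Let
\[
\epsilon:=\alpha/100,\qquad N^\epsilon\le L\le N^{2\epsilon},\qquad\caB:=\{|\xi|<L\}.
\]
Note that $|\xi|^2=2x^2-\re\xi^2$. By Taylor's formula and \eqref{eq:u}, there is a deterministic holomorphic polynomial $h$ of degree at most two such that, for $|\xi|\le2L$,
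\begin{equation}\label{eq:taylor}
NQ=2x^2+2\re h+O(L^3N^{-1/2}),\qquad N\check Q=2x_-^2+2\re h+O(N^{-c}).
\end{equation}
For a domain $\Omega$ we write $\langle f,g\rangle_\Omega:=\int_\Omega f\bar g\,e^{-2x^2}\dd^2\xi$, and $\|f\|_\Omega$ for the associated norm.

Let $J$ be the set of indices of the eigenvalues in $\caB$, and let $n:=|J|$ and $\bY:=\bH^J$. Let $\caF$ be the $\sigma$-algebra generated by $n$ and the unitary equivalence class of $\bY$. The eigenvalues outside $\caB$ are $\caF$-measurable. So is the space
\[
\caH:=\{q\,p_\bY\,e^{-h}:\ q\text{ a polynomial of degree less than }n\}.
\]
Let $\caK$ be the reproducing kernel of $\caH$ with respect to $\langle\cdot,\cdot\rangle_\caB$. The two key steps are the following.

\begin{prop}\label{prop:det}
Almost surely on the event that $\bY$ is typical and $1\le n\le CL^2$, the conditional density given $\caF$ of the randomly ordered eigenvalues in $\caB$ equals $1+O(N^{-c})$ times the probability density on $\caB^n$ proportional to
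\begin{equation}\label{eq:gas}
\prod_{i<j}|\xi_i-\xi_j|^2\prod_i\big|(p_\bY e^{-h})(\xi_i)\big|^2e^{-2x_i^2}.
\end{equation}
The error is uniform on $\caB^n$.
\end{prop}

The second step is deterministic. Put
\[
\varrho(a):=\frac1{2\pi}\erfc(\sqrt2a),\qquad\caK_0(\xi,\zeta):=\frac1{2\pi}e^{(\xi+\bar\zeta)^2/2}\erfc\Big(\frac{\xi+\bar\zeta}{\sqrt2}\Big).
\]

\begin{prop}\label{prop:kernel}
Fix $C_2,\kappa\ge1$. Let $f_0$ be an entire function with at most $N$ zeros $\xi_j=x_j+\ii y_j$ in $\caB$. Assume that
\begin{itemize}
\item[(a)] $|f_0(\xi)|\le2e^{x_-^2}$ for $|\xi|\le2L$;
\item[(b)] $|f_0(\xi)|\ge N^{-C_2}e^{x_-^2}$ for $|\xi|=L$;
\item[(c)] $|f_0'(\xi_j)|\ge N^{-C_2}e^{x_j^2}$ and $|\xi_j|\le L-N^{-C_2}$ for every $j$.
\end{itemize}
Let $\caK$ be the reproducing kernel of $\mathrm{span}_j\{f_0(\xi)/(\xi-\xi_j)\}$ with respect to $\langle\cdot,\cdot\rangle_\caB$. Then
\begin{align}
\caK(\zeta,\zeta)e^{-2a^2}&=\varrho(a)\big(1+O(N^{-c})\big)&&\text{for }\zeta=a+\ii b,\ |a|\le\kappa\sqrt{\log N},\ |b|\le L/2,\label{eq:diag}\\
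\caK(\xi,\zeta)&=\caK_0(\xi,\zeta)+O(N^{-c})&&\text{for }|\xi|,|\zeta|\le\kappa,\label{eq:offdiag}
\end{align}
where $c>0$ depends only on $\epsilon$.
\end{prop}

\begin{cor}\label{cor:cond}
Fix $\kappa\ge1$. On an $\caF$-measurable event of high probability, the kernel $\caK$ of $\caH$ satisfies \eqref{eq:diag} and \eqref{eq:offdiag}, and the conditional $k$-point function in $\caB$ is
\[
\big(1+O(N^{-c})\big)\det\big[\caK(\xi_i,\xi_j)e^{-x_i^2-x_j^2}\big]_{i,j\le k}.
\]
\end{cor}

\begin{proof}
By Proposition~\ref{prop:G}(iii) and Theorems~\ref{thm:shape} and \ref{thm:noout}(ii), with high probability $\bY$ is typical and $1\le n\le CL^2$. The density \eqref{eq:gas} defines the determinantal process of the space $\caH$, so the formula follows from Proposition~\ref{prop:det}.

Let $f_0:=M^{-1/2}p\,e^{-h}$. The functions $f_0(\xi)/(\xi-\xi_j)$, $j\in J$, span $\caH$. By \eqref{eq:wegner}, for large $C$ there is with high probability no eigenvalue within distance $N^{-C}$ of $\partial\caB$. Then \eqref{eq:p}, \eqref{eq:p'} and \eqref{eq:taylor} give (a)--(c). Hence \eqref{eq:diag} and \eqref{eq:offdiag} hold with high probability. These two estimates, with their constants fixed, involve only $\caH$. The event on which they hold is therefore $\caF$-measurable, although $f_0$ is not.
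\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}}
Apply Corollary~\ref{cor:cond} with $L=N^\epsilon$ and $D=k+1$, and with $\kappa$ so large that $\mathcal C\subset B(0,\kappa)^k$. The exceptional event contributes at most $CN^{k-D}$ to the total mass of $p_k^{(N)}$. On the good event, the conditional $k$-point function on $\mathcal C$ equals
\[
\det\big[\caK_0(\xi_i,\xi_j)e^{-x_i^2-x_j^2}\big]_{i,j\le k}+O(N^{-c}).
\]
We have $\xi^2/2-x^2=-|\xi|^2/2+\ii xy$, and the phases $e^{\pm\ii x_jy_j}$ cancel in the determinant. So this determinant is $p_k^{\rm Gin}(\xi_1,\dots,\xi_k)$. Taking the expectation proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:gumbel}}
By Theorem~\ref{thm:shape} we have $c\le\ell\le C$, so $2s_N/\log N\to1$. By Theorem~\ref{thm:noout}(i), we may discard the region $T+s_N>2\kappa^2\log N$ for a large constant $\kappa$. We use Corollary~\ref{cor:cond} with $2\kappa$ in place of $\kappa$ and with $D=10$, so that exceptional events are negligible below.

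Cut $\Gamma$ into arcs $\Gamma_i$ with $\ell(\Gamma_i)=N^{-1/2}$ and one shorter remainder. Let $\mathcal N_i$ be the number of eigenvalues in the cell
\[
\Omega_i:=\{z\notin\bbS:\ \hat z\in\Gamma_i,\ s<T(z)\le2\kappa^2\log N-s_N\}.
\]
Take an endpoint of $\Gamma_i$ as the base point. In the region $|\xi|\le N^{2\epsilon}$, the boundary is a graph over the $y$-axis with height and slope $O(N^{-c})$. Hence, up to displacements of its sides by $O(N^{-c})$, the cell $\Omega_i$ is a rectangle of height one over the interval $\sqrt{(s_N+s)/2}<x\le\kappa\sqrt{\log N}$. The same is true of every cell within distance $2N^\epsilon$. As $a\to\infty$,
\[
\int_a^\infty\varrho=(1+o(1))\frac{e^{-2a^2}}{4(2\pi)^{3/2}a^2}.
\]
The integral of $\varrho(x)$ over each of these cells is thus $(1+o(1))\theta$, where $\theta:=e^{-s}/(\ell\sqrt N)$.

Let $\caB_i$ and $\caF_i$ be the disc and the $\sigma$-algebra for $L=N^\epsilon$. Write $j\sim i$ if $\Omega_j$ meets $\caB_i$; there are $O(N^\epsilon)$ such $j$. Corollary~\ref{cor:cond} gives, uniformly in $i$,
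\begin{equation}\label{eq:cells}
\E\big|\E[\mathcal N_i\mid\caF_i]-\theta\big|=o(\theta),\qquad\E\Big[\mathcal N_i\Big(\sum_{j\sim i}\mathcal N_j-1\Big)\Big]\le CN^{\epsilon-1}.
\end{equation}
For the second bound we used the corollary with $L=N^{2\epsilon}$, and estimated the $2\times2$ determinant by the product of its diagonal entries. In the same way, the cell over the remainder arc is empty with probability $1-O(N^{-1/2})$.

Let $\mathcal N:=\sum_i\mathcal N_i$ and $\mathcal N^{(i)}:=\sum_{j\not\sim i}\mathcal N_j$. The latter is $\caF_i$-measurable, and $\P(\mathcal N\ne\mathcal N^{(i)})=O(N^{\epsilon-1/2})$. There are $\sqrt N\ell(\Gamma)+O(1)$ cells. By \eqref{eq:cells}, uniformly over functions $g$ with $|g|\le1$,
\[
\E[\mathcal Ng(\mathcal N)]=\sum_i\E\big[\mathcal N_i\,g(\mathcal N^{(i)}+1)\big]+o(1)=\frac{e^{-s}\ell(\Gamma)}\ell\,\E g(\mathcal N+1)+o(1).
\]
The solutions of the Stein--Chen equation for indicator functions are bounded by one \cite[Section 1.1]{BHJ}. This proves the Poisson approximation, and $\Gamma=\partial\bbS$ gives the law of $\max_jT(\lambda_j)$.

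If $V$ is invariant under phases, then $G(e^{\ii\theta}z,e^{\ii\theta}\bY)=G(z,\bY)$ for all real $\theta$. Hence $Q$ is radial and the Jordan domain $\bbS$ is a disc. Outside it, $|z|=\rho+\sqrt{(s_N+T(z))/(2N\sigma(\rho))}$. Expanding the square root gives the last claim.\qed

\section{Proof of Proposition \ref{prop:det}}\label{sec:det}

Apply \eqref{eq:schur} to functions $\phi$ that vanish unless $\lambda_1,\dots,\lambda_n$ lie in $\caB$ and $Y_1$ has no eigenvalue in $\caB$. This shows that the conditional density is proportional to
\[
\prod_{i<j}|\lambda_i-\lambda_j|^2\prod_i|p_\bY(\lambda_i)|^2\,W(\lambda,\bY).
\]
By \eqref{eq:taylor} and $nL^3N^{-1/2}\le N^{-c}$, it suffices to prove that
\[
\Phi(\lambda):=\log W(\lambda,\bY)+N\sum_{i\le n}Q(\lambda_i)
\]
has oscillation $O(N^{-c})$ on $\caB^n$.

We first vary $z=\lambda_1$ with $\lambda'=(\lambda_2,\dots,\lambda_n)$ fixed. Each tuple $\bY'$ in \eqref{eq:WG} satisfies $\|\bY'\|\le2K$, and the matrices of $\bY'-0_{n-1}\oplus\bY$ have rank at most $2n$. Since $\bY$ is typical, Proposition~\ref{prop:G}(ii) shows that $\varphi:=G(\cdot,\bY')-Q$ satisfies $|\varphi|\le CL^2/N$ on $\bbD$. The third derivatives of $\varphi$ are bounded. Symmetric difference quotients with step $(L^2/N)^{1/3}$ therefore give
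\[
|\nabla_z\varphi|\le C(L^2/N)^{2/3}\qquad\text{for }|z|\le3r .
\]
In the variable $z$, the disc $\caB$ has radius at most $LN^{-1/2}$. Hence $N\varphi$ oscillates by at most $CL^{7/3}N^{-1/6}$ on $\caB$, uniformly in $\bX'$.

Neither the domain of integration in \eqref{eq:WG} nor $V(\bY')$ depends on $z$. So the same bound holds for the oscillation of $\Phi$ in its first variable. By the symmetry in Lemma~\ref{lem:schur}, it holds in every variable. The total oscillation is at most
\[
CnL^{7/3}N^{-1/6}\le CL^{13/3}N^{-1/6}\le N^{-c},
\]
because $L\le N^{1/50}$.\qed

\section{Proof of Proposition \ref{prop:kernel}}\label{sec:kernel}

In this section $\caH$ denotes the span in the statement of the proposition.

\subsection{Model kernels}
For $\zeta=a+\ii b$ and a measurable function $\chi:\R\to[0,1]$, define the entire function
\[
k_\chi(\xi):=c_*\int_\R\chi(t)\,e^{2(\xi+\bar\zeta)t-2t^2}\dd t,\qquad c_*:=\sqrt2\,\pi^{-3/2}.
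\]
Plancherel's theorem in $y$ and Gaussian integration give
\begin{equation}\label{eq:k}
\|k_\chi\|_\C^2=k_{\chi^2}(\zeta)\le k_\chi(\zeta),\qquad k_{\lone(t\le s)}(\zeta)=e^{2a^2}\varrho(a-s),\qquad k_{\lone(t\le0)}=\caK_0(\cdot,\zeta).
\end{equation}
For $\chi\equiv1$ we get $k_1(\xi)=\pi^{-1}e^{(\xi+\bar\zeta)^2/2}$. Thus $|k_1|^2e^{-2x^2}=\pi^{-2}e^{2a^2-|\xi-\zeta|^2}$. Also, $\bar k_1e^{-2x^2}$ is the product of $\pi^{-1}e^{-|\xi-\zeta|^2}$ and an entire function of $\xi$ that equals one at $\zeta$. For entire $f$ and every $\zeta\in\C$, the mean value property and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:repr}
\langle f,k_1\rangle_{B(\zeta,s)}=(1-e^{-s^2})f(\zeta),\qquad|f(\zeta)|e^{-a^2}\le C(1+s^{-1})\|f\|_{B(\zeta,s)} .
\end{equation}

From now on $\zeta$ is as in \eqref{eq:diag}, so that $e^{a^2}\le N^C$. Let $\delta:=L^{-1/2}$. Choose smooth functions $\chi_\pm$ with $|\chi_\pm^{(q)}|\le C_q\delta^{-q}$ and
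\[
\lone(t\le-2\delta)\le\chi_-(t)\le\lone(t\le-\delta),\qquad\lone(t\le\delta)\le\chi_+(t)\le\lone(t\le2\delta).
\]
With $E(s):=\int_{-\infty}^se^{-2t^2}\dd t$, define
\[
\Theta(\xi):=2c_*\int_\R(1-\chi_+(t))\,e^{2(\zeta-\xi)t}E(x-t)\,\dd t .
\]
Since $\bar\partial E(x-t)=\frac12e^{-2(x-t)^2}$ and $2x-\xi=\bar\xi$, we have
\begin{equation}\label{eq:dbar}
\bar\partial\Theta=\overline{k_{1-\chi_+}}\,e^{-2x^2}.
\end{equation}

\begin{lem}\label{lem:decay}
On the circle $|\xi|=L$ we have $k_{\chi_-}=O(N^{-\infty})e^{x_-^2}$ and $\Theta=O(N^{-\infty})e^{-x_-^2}$.
\end{lem}

\begin{proof}
Write $k_{\chi_-}=\int e^{2\ii(y-b)t}\phi_-(t)\dd t$ and $\Theta=\int e^{-2\ii(y-b)t}\phi_+(t)\dd t$, where
\[
\phi_-(t)=c_*\chi_-(t)e^{2at}e^{2xt-2t^2},\qquad\phi_+(t)=2c_*(1-\chi_+(t))e^{2at}e^{-2xt}E(x-t).
\]
We have $|E^{(q)}(s)|\le C_q(1+|s|)^qe^{-2s_-^2}$, and
\begin{align*}
2xt-2t^2&\le x_-^2-\delta|x|-t^2/2+1&&(t\le-\delta),\\
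-2xt-2(t-x)_+^2&\le-x_-^2-\delta|x|-t^2/2+1&&(t\ge\delta).
\end{align*}
For $x<0$, the first inequality follows from $2|xt|\le\frac23x^2+\frac32t^2$. For $x\ge0$, the second follows from $2xt+2(t-x)_+^2\ge xt+t^2/2$. The other two cases are immediate.

Each $t$-derivative costs at most a factor $C(\delta^{-1}+|x|+|t|)$, and $2at\le4a^2+t^2/4$. Therefore, for every $q\ge0$,
\[
\int|\phi_\mp^{(q)}(t)|\,\dd t\le C_q\,e^{4a^2}\delta^{-q}\,e^{\pm x_-^2-\delta|x|/2}.
\]
On the circle, either $|x|\ge L/2$ or $|y-b|\ge L/4$. In the first case we take $q=0$ and gain $e^{-\sqrt L/4}$. In the second case we integrate by parts $q$ times and gain $C_q(\delta L)^{-q}=C_qL^{-q/2}$. The claim follows since $L\ge N^\epsilon$ and $q$ is arbitrary.
\end{proof}

\subsection{The upper bound}
Let $f\in\caH$ with $\|f\|_\caB=1$. By \eqref{eq:repr} and (c), we have $|f(\xi_j)|\le N^Ce^{x_j^2}$, so $|f(\xi_j)/f_0'(\xi_j)|\le N^C$. By (a) and the maximum principle in $B(\xi_j,1/L)$, we have $|f_0(\xi)/(\xi-\xi_j)|\le CLe^{x_-^2}$ for $|\xi|\le L$. Lagrange's formula
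\[
f(\xi)=\sum_j\frac{f(\xi_j)}{f_0'(\xi_j)}\,\frac{f_0(\xi)}{\xi-\xi_j}
\]
then gives $|f(\xi)|\le N^Ce^{x_-^2}$ for $|\xi|\le L$. By \eqref{eq:dbar}, Stokes' theorem and Lemma~\ref{lem:decay},
\[
\langle f,k_{1-\chi_+}\rangle_\caB=\int_\caB\bar\partial(f\Theta)\,\dd^2\xi=\frac1{2\ii}\oint_{\partial\caB}f\Theta\,\dd\xi=O(N^{-\infty}).
\]
On the other hand, \eqref{eq:repr} with $s=L/4$ and the Gaussian decay of $k_1$ give $\langle f,k_1\rangle_\caB=f(\zeta)+O(N^{-\infty})$. Subtracting, we find $f(\zeta)=\langle f,k_{\chi_+}\rangle_\caB+O(N^{-\infty})$. The supremum of $|f(\zeta)|^2$ over all such $f$ is $\caK(\zeta,\zeta)$. Hence, by \eqref{eq:k},
\begin{equation}\label{eq:upper}
\caK(\zeta,\zeta)\le e^{2a^2}\varrho(a-2\delta)+O(N^{-\infty}).
\end{equation}

\subsection{The lower bound and conclusion}
Write $k:=k_{\chi_-}$, and let $g\in\caH$ interpolate $k$ at the zeros of $f_0$ in $\caB$. By the residue theorem, for $\xi\in\caB$,
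\[
g(\xi):=\sum_j\frac{k(\xi_j)}{f_0'(\xi_j)}\,\frac{f_0(\xi)}{\xi-\xi_j}=k(\xi)-\frac{f_0(\xi)}{2\pi\ii}\oint_{\partial\caB}\frac{k(w)}{f_0(w)}\,\frac{\dd w}{w-\xi}.
\]
By (b) and Lemma~\ref{lem:decay}, $k/f_0=O(N^{-\infty})$ on $\partial\caB$. Together with (a), this gives
\[
|g(\xi)-k(\xi)|\,e^{-x^2}\le O(N^{-\infty})\log\frac{2L}{L-|\xi|},\qquad\xi\in\caB .
\]
The logarithm is square integrable, so $\|g-k\|_\caB$ and $|g(\zeta)-k(\zeta)|$ are both $O(N^{-\infty})$. The reproducing property and \eqref{eq:k} now give
\begin{equation}\label{eq:lower}
\begin{split}
0\le\|\caK(\cdot,\zeta)-g\|_\caB^2&=\caK(\zeta,\zeta)-2\re g(\zeta)+\|g\|_\caB^2\\
&\le\caK(\zeta,\zeta)-e^{2a^2}\varrho(a+2\delta)+O(N^{-\infty}).
\end{split}
\end{equation}

For $|a|\le\kappa\sqrt{\log N}$ we have $\varrho(a)\ge N^{-C}$ and $\varrho(a\pm2\delta)=\varrho(a)(1+O(\delta\sqrt{\log N}))$. So \eqref{eq:upper} and \eqref{eq:lower} prove \eqref{eq:diag}. For $|\zeta|\le\kappa$, they also give $\|\caK(\cdot,\zeta)-k\|_\caB^2\le C\delta$. By \eqref{eq:k} we have $\|k-\caK_0(\cdot,\zeta)\|_\C^2\le C\delta$ as well. The second estimate in \eqref{eq:repr} turns these norm bounds into \eqref{eq:offdiag}.\qed

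\section{The effective potential: Proof of Proposition \ref{prop:G}}\label{sec:G}

\subsection{Log-concave estimates}
Let $\Psi$ be a lower semicontinuous function on $\C^d$ with values in $(-\infty,\infty]$, such that $\Psi(w)-|w|^2$ is convex. Let $w$ have a density proportional to $e^{-N\Psi}$, and let $w_*$ be the minimizer of $\Psi$. For every real $1$-Lipschitz function $f$,
\begin{equation}\label{eq:conc}
\mathrm{Var}\,f(w)\le\frac1{2N},\qquad\P\big(f(w)-\E f(w)>s\big)\le e^{-Ns^2},\qquad\E|w-w_*|^2\le\frac dN .
\end{equation}
The first two bounds are the Brascamp--Lieb inequality \cite{BL} and Gaussian concentration \cite{Le}. For the third, $\Psi(w)-|w-w_*|^2$ is nondecreasing along rays from $w_*$, so $|w-w_*|$ is stochastically smaller than in the Gaussian case.

Suppose that $w=\bX$ takes values in a linear space of $m$-tuples of size $N$. The unit sphere of $\C^N$ has a $1/4$-net with at most $9^{2N}$ points. Applying \eqref{eq:conc} with $s=4$ to the bilinear forms on this net, we obtain
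\begin{equation}\label{eq:net}
\P(\|\bX-\E\bX\|>8)\le m\,9^{4N}e^{-16N}\le e^{-N}.
\end{equation}

The convex function $V-\|\cdot\|_2^2$ vanishes at the origin together with its gradient. Hence $V\ge\|\cdot\|_2^2$, the minimizer of $V$ is $0$, and $\E\|\bH\|_2^2\le mN$. By invariance each $\E H_i$ is a multiple of the identity, so $\|\E\bH\|\le\sqrt m$. Thus
\begin{equation}\label{eq:norm}
\P(\|\bH\|>r)\le e^{-N}.
\end{equation}

\begin{lem}\label{lem:slice}
Let $\lambda\in\bbD^n$ and $\|\bY\|\le2K$. Let $\bX\in\caE_n$ have a density proportional to $e^{-NV(\lambda\oplus\bY+\bX)}$, and let $\bb^{(i)}$ be the part of $\bX$ in the $i$-th row and column. Then $\|\bX\|\le K$ and $\|\bb^{(1)}\|_2\le K$ with probability at least $1-2e^{-N}$.
\end{lem}

\begin{proof}
Fix $i\le n$. Changing the sign of the $i$-th basis vector preserves the law of $\bX$. It changes the sign of the off-diagonal entries of $\bb^{(i)}$ and nothing else. Hence $\E\bX$ is a tuple of diagonal matrices.

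Now condition on the entries outside the $i$-th row and column. By the same symmetry, the unique minimizer $\bb_*$ of $V$ as a function of $\bb^{(i)}$ has no off-diagonal entries. Since $V$ is additive over direct sums, its diagonal entries $\mathbf a\in\C^{m-1}$ minimize the scalar potential $V(\lambda_i,\mathbf a)$. Therefore
\begin{equation}\label{eq:bstar}
\|\bb_*\|_2^2=|\mathbf a|^2\le V(\lambda_i,\mathbf a)\le V(\lambda_i,0).
\end{equation}
The vector $\bb^{(i)}$ has at most $2mN$ free entries. So \eqref{eq:conc} and \eqref{eq:const} give $\E\|\bb^{(i)}\|_2\le K-4r$, and in particular $\|\E\bX\|\le K-4r$. The claims follow from \eqref{eq:conc} and \eqref{eq:net}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:G}}
Invariance of $G$ is clear from \eqref{eq:G}. Put
\[
F(z,\bb,\bY):=V(z\oplus\bY+\bb)-V(\bY).
\]
For $z\in\bbD$, $\|\bY\|\le2K$ and $\|\bb\|_2\le3K$, the norms of both arguments of $V$ are below $R$. Expand the trace of each monomial of $P$ according to the decomposition $\C\oplus\C^{N-1}$. The terms that never visit the first block add up to $V(\bY)$. Hence $F$ is the real part of a fixed polynomial in $z$, the $(1,1)$ entries of $\bb$, their conjugates, and finitely many forms
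\begin{equation}\label{eq:forms}
\beta^*\,\mathfrak w(\bY)\,\beta' .
\end{equation}
Here $\mathfrak w(\bY)$ is a word in the $Y_i$ and $Y_i^*$. The vectors $\beta,\beta'\in\C^{N-1}$ are off-diagonal parts of first columns of the matrices of $\bb$ or of their adjoints. In particular, on this set the derivatives of $F$ in $(z,\bb)$ of order at most three are bounded by $C$ as multilinear forms.

\emph{Proof of (iv).} Split $\bX\in\caE_n$ into $\bb=\bb^{(1)}$ and the rest, $\bX'$. Since $\|\bX'\|\le\|\bX\|$, Lemma~\ref{lem:slice} shows that restricting the integral defining $W$ to $\{\|\bb\|_2\le K,\ \|\bX'\|\le K\}$ changes it by a factor $1+O(e^{-N})$. Integration over $\bb$ gives \eqref{eq:WG}.

\emph{Proof of (ii).} Let $\bb$ have a density proportional to $e^{-NF(z,\bb,\widetilde\bY)}$ on $\{\|\bb\|_2\le K\}$. The vectors $\beta$ in \eqref{eq:forms} are centered, by the sign symmetry. Thus \eqref{eq:conc} gives $\E|e^*\beta|^2\le1/N$ for every unit vector $e$. By the singular value decomposition, $\E|\beta^*S\beta'|\le\|S\|_1/N$ for every matrix $S$. Jensen's inequality now yields
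\begin{align*}
G(z,\bY)-G(z,\widetilde\bY)&\le\E\big[F(z,\bb,\bY)-F(z,\bb,\widetilde\bY)\big]\\
&\le\frac CN\sum_{\mathfrak w}\|\mathfrak w(\bY)-\mathfrak w(\widetilde\bY)\|_1\le\frac CN\|\bY-\widetilde\bY\|_1 .
\end{align*}
Exchanging $\bY$ and $\widetilde\bY$ proves (ii).

\emph{Proof of (i).} The function $F-|z|^2$ is jointly convex in $(z,\bb)$. So $G-|z|^2$ is convex by Pr\'ekopa's theorem. The gradient of $G$ is an average of $\nabla_zF$ and is therefore bounded.

For the higher derivatives we fix $\bY$ and first remove the constraint on $\bb$. Choose a smooth $\vartheta$ with $\vartheta=1$ on $[0,4K^2]$ and $\vartheta=0$ on $[9K^2,\infty)$. Choose a smooth convex $\omega$ with $\omega=0$ on $[0,K^2]$ and $\omega'=1$ on $[4K^2,\infty)$. For $\bb\in\caE_1$, set
\[
\widetilde F(z,\bb):=\vartheta(\|\bb\|_2^2)\big(F-\|\bb\|_2^2\big)+\|\bb\|_2^2+C_*\,\omega(\|\bb\|_2^2),
\]
where the first term is zero for $\|\bb\|_2\ge3K$. If the constant $C_*$ is large, then $\widetilde F-\|\bb\|_2^2$ is convex in $\bb$. Moreover, $\nabla_z\widetilde F$ and all second and third derivatives of $\widetilde F$ are bounded. Let $\widetilde G:=-N^{-1}\log\int_{\caE_1}e^{-N\widetilde F}\dd\bb$.

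Since $\widetilde F=F$ for $\|\bb\|_2\le K$, the minimizer of $\widetilde F$ is still the point $\bb_*$ of \eqref{eq:bstar}. By \eqref{eq:conc}, the probability $\eta(z)$ of $\{\|\bb\|_2>K\}$ under the density proportional to $e^{-N\widetilde F}$ is at most $e^{-N}$. Differentiating the ratio of integrals that defines $\eta$, we see that its derivatives of order at most three are $O(N^3e^{-N})$. As $G-\widetilde G=-N^{-1}\log(1-\eta)$, it suffices to bound the derivatives of $\widetilde G$.

Consider the Langevin dynamics
\[
\dd\bb_t=-\nabla_\bb\widetilde F(z,\bb_t)\,\dd t+\sqrt{2/N}\,\dd\mathbf B_t,\qquad\bb_0=0,
\]
with the same standard Brownian motion $\mathbf B$ for all $z$. Let primes denote derivatives in $z$ in a unit direction $e$. Then $\bb_0'=\bb_0''=0$, and
\begin{align*}
\partial_t\bb_t'&=-(\nabla_\bb^2\widetilde F)\,\bb_t'-\partial_e\nabla_\bb\widetilde F,\\
\partial_t\bb_t''&=-(\nabla_\bb^2\widetilde F)\,\bb_t''-\nabla^2(\nabla_\bb\widetilde F)\big[(e,\bb_t'),(e,\bb_t')\big].
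\end{align*}
Since $\nabla_\bb^2\widetilde F\ge2$, the first equation gives $\|\bb_t'\|_2\le C$, and then the second gives $\|\bb_t''\|_2\le C$, for all $t$. Hence the first and second derivatives of $z\mapsto\E(\nabla_z\widetilde F)(z,\bb_t)$ are bounded uniformly in $t$ and $N$. As $t\to\infty$, the law of $\bb_t$ converges to the density proportional to $e^{-N\widetilde F}$. So these functions converge pointwise to the smooth function $\nabla\widetilde G$, which inherits both bounds.

\emph{Proof of (iii).} The law of $\bH$ conditioned on $\{\|\bH\|\le r\}$ satisfies \eqref{eq:conc}. By (ii), the function $\bH\mapsto G(z,\bH^\circ)$ is $CN^{-1/2}$-Lipschitz on this set with respect to $\|\cdot\|_2$. So it deviates from $Q(z)$ by more than $\log N/N$ with conditional probability at most $2e^{-c(\log N)^2}$. We take a union bound over a grid of mesh $1/N$ and use (i) and \eqref{eq:norm}. With high probability,
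\[
\|\bH\|\le r,\qquad\sup_{z\in\bbD}|G(z,\bH^\circ)-Q(z)|\le2\log N/N .
\]

On this event, let $\bY$ be the compression of $\bH$ to the orthogonal complement of an $n$-dimensional subspace. Pick a unit vector $e$ in that subspace. There is a unitary $U$ with $\mathrm{rank}(U-1)\le2$ that maps the first basis vector to $e$. Then $\|(U^*\bH U)^\circ-\bH^\circ\|_1\le C$. The tuple $(U^*\bH U)^\circ$ is the compression of $\bH$ to $e^\perp$. In a suitable orthonormal basis, it differs from $0_{n-1}\oplus\bY$ by matrices of rank at most $2n$ and norm at most $2r$. Two applications of (ii), together with the invariance of $G$, show that $\bY$ is typical.\qed

\appendix
\section{The support of $\mu$: Proof of Proposition \ref{prop:drop}}\label{app}

\subsection{Known facts on the obstacle problem}
In this appendix $\bbS$ denotes the set $\{u=0\}\subset\bbD$. We show below that it equals $\supp\mu$. We use the following results. For (O1) see \cite[Chapter I]{ST}. For (O2)--(O4) see \cite{Ca1,Ca2}, and \cite{Bl,Mo} for a variable right-hand side. In our case $\Delta Q=4\sigma$ is Lipschitz and at least $4$.
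\begin{itemize}
\item[(O1)] The function $\check Q$ is continuous. It is the largest subharmonic function on $\C$ that is at most $Q$ on $\bbD$ and at most $\log|z|^2+O(1)$ at infinity. In particular, $u$ depends continuously on $Q$ in the uniform norm.
\item[(O2)] In the interior of $\bbD$, the function $u$ is locally $C^{1,1}$ and $\Delta u=4\sigma\lone_{\{u>0\}}$. If $z$ lies in the closure of $\{u>0\}$ and $B(z,s)\subset\bbD$, then $\sup_{B(z,s)}u\ge s^2$.
\item[(O3)] Let $z_0\in\partial\bbS$ be an interior point of $\bbD$, and let $u_s(w):=s^{-2}u(z_0+sw)$. Along a sequence $s\to0$, the functions $u_s$ converge in $C^1_{\rm loc}$. The limit is either a half-plane solution $2\sigma(z_0)(\re\bar\nu w)_+^2$ with $|\nu|=1$, or a nonnegative quadratic form $q$ with $\Delta q=4\sigma(z_0)$.
\item[(O4)] There are $\epsilon_0,\alpha\in(0,1)$, depending on $C_0$, with the following property. Suppose that $s\le\epsilon_0$, that $B(z_0,s)\subset\bbD$, and that $u_s$ is within $\epsilon_0$ of a half-plane solution on the unit disc. Then in $B(z_0,\epsilon_0s)$ the set $\bbS$ is the subgraph of a function whose $C^{1,\alpha}$ norm is bounded in terms of $C_0$ and $s$.
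\end{itemize}

\subsection{Localization}
Let $z_*$ be the minimizer of $Q$, and let $z\in\bbS$ maximize $d:=|z-z_*|$. Let $w$ lie on the segment from $z_*$ to $(z_*+z)/2$. The function $Q-|\cdot-z_*|^2$ is nondecreasing along rays from $z_*$, so
\[
\tfrac34d^2\le Q(z)-Q(w)\le\check Q(z)-\check Q(w)\le2\log(2d)-2\int\log|w-w'|\,\dd\mu(w').
\]
For every $w'$, the average of $\log|w-w'|$ over the segment is at least $\log(d/4)-1$. Hence $\frac34d^2\le2\log8+2$, and $d<3$. So $\bbS\subset\{|z|\le2r+3\}$, and (O2) gives $\dd\mu=\pi^{-1}\sigma\lone_\bbS\,\dd^2z$.

\subsection{A retraction onto $\bbS$}
The Cauchy transform $g(z):=\partial\check Q(z)=\int(z-w)^{-1}\dd\mu(w)$ is continuous on the Riemann sphere and holomorphic outside $\bbS$. On $\bbS$ it equals $\partial Q$, because $\nabla u=0$ there.

We claim that every value of $g$ is attained on $\bbS$. Let $\gamma\notin g(\bbS)$. The function $g-\gamma$ does not vanish identically on any component of the complement of $\bbS$, since the boundary of that component lies in $\bbS$. Its zero set is therefore discrete and compact, hence finite. It has a positive winding number around each zero. On the sphere these winding numbers add up to zero, so there are no zeros. This proves the claim.

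By uniform convexity, $|\partial Q(z)-\partial Q(w)|\ge|z-w|$. Therefore
\[
\tau:=(\partial Q)^{-1}\circ\partial\check Q:\ \C\to\bbS
\]
is well defined and continuous, and it is the identity on $\bbS$. As a retract of the plane, $\bbS$ is connected and contractible.

\subsection{There are no singular points}
Suppose that the limit in (O3) is a quadratic form $q$. Let $q_0$ be the quadratic part of the Taylor expansion of $Q$ at $z_0$. It is positive definite, and $q_0-q$ is harmonic. Along the sequence in (O3),
\[
s^{-1}\big(\tau(z_0+sw)-z_0\big)\to\Lambda w,\qquad\Lambda:=(\nabla^2q_0)^{-1}\nabla^2(q_0-q).
\]
Since $u\circ\tau=0$, we obtain $q(\Lambda w)=0$ for all $w$. As $q\ne0$, the real $2\times2$ matrix $\Lambda$ is singular. So $\nabla^2(q_0-q)$ is symmetric, traceless and singular, and it must vanish. Thus $q=q_0$ is positive definite. Consequently $u>0$ on arbitrarily small circles around $z_0$. This is impossible, because $\bbS$ is connected, contains $z_0$, and has positive area. Hence the limit in (O3) is always a half-plane solution.

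\subsection{Uniform estimates}
Modulo constants, the potentials allowed in Proposition~\ref{prop:drop} form a compact set in $C^2(\bbD)$. We claim that the hypothesis of (O4) holds at every boundary point with some $s\ge s_0$, where $s_0>0$ depends only on $C_0$ and $r$. If not, take a sequence of counterexamples with $Q_n\to Q$ and boundary points $z_n\to z_0$. By (O1), $u_n\to u$ uniformly, and by (O2), $z_0\in\partial\bbS$. By the previous step, the hypothesis holds for $(u,z_0)$ at some scale $s$, with error at most $\epsilon_0/2$. It then holds for $(u_n,z_n)$ at the same scale for large $n$, a contradiction.

So $\partial\bbS$ is uniformly $C^{1,\alpha}$. Being a compact contractible surface with boundary, $\bbS$ is the closure of a Jordan domain. In particular $\bbS=\supp\mu$.

The first derivatives of $u$ are Lipschitz, vanish on $\partial\bbS$, and have a bounded Laplacian outside $\bbS$. By the boundary estimate \cite[Corollary 8.36]{GT}, $u$ is uniformly $C^{2,\alpha}$ up to $\partial\bbS$ from the outside. Since $\nabla u=0$ along the boundary, the Hessian of $u$ at $z_0$ from the outside is $4\sigma(z_0)\,\nu\otimes\nu$. Taylor's formula gives the expansion in \eqref{eq:u}. Indeed, between $\partial\bbS$ and its tangent line both $u$ and the main term are $O(|z-z_0|^{2+2\alpha})$.

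Applying the expansion at a nearest boundary point proves the lower bound in \eqref{eq:u} for $\dist(z,\bbS)\le s_1$, with a uniform $s_1>0$. Suppose that it fails at larger distances. Then there are $Q_n\to Q$ and $z_n\to z$ such that $u_n(z_n)\to0$ and $u_n>0$ on $B(z_n,s_1)$. The point $z$ lies in the limiting set $\bbS$, which is the closure of its interior. So $u$ vanishes on some disc inside $B(z,s_1/2)$. For large $n$ this contradicts the lower bound in (O2) for $u_n$.\qed

\end{document}
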